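\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{con}[lem]{Conjecture}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\Sym}{{\mathfrak{S}}}

\begin{document}

\title{The Nonexistence of Fan Realizations for Multi-Cluster Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cluster complex of a root system is realized by a complete simplicial fan. Its generalizations known as multi-cluster complexes, which in type $A$ are the complexes of $k$-triangulations of a polygon, are spheres, and fans realizing them have been sought as a step toward the conjectured multiassociahedra. In this paper, the multi-cluster complexes in type $A_n$, $B_n$, and $D_n$ are shown to have no realization as a complete fan once $n$ and $k$ are large. Even the local requirement that adjacent cones lie on opposite sides of their common wall cannot be met.
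\end{abstract}

\maketitle

\section{Introduction}

In \cite{FZ}, Fomin and Zelevinsky attached to a root system $\Phi$ the {\em cluster complex} $\Delta(\Phi)$, whose vertices are the positive roots and the negative simple roots. In type $A$, its faces are the dissections of a convex polygon. The geometry of this complex is described by the following result.

\begin{thm}\label{thm:FZ} {\rm (\cite{FZ,CFZ})}
The cones spanned by the faces of $\Delta(\Phi)$ form a complete simplicial fan, which is the normal fan of a simple polytope.
\end{thm}

There are two well-known ways to add a parameter to $\Delta(\Phi)$ while retaining the polygon model and its rotation. The first gives the generalized cluster complexes $\Delta^s(\Phi)$ of Fomin and Reading \cite{FR}, for whose faces Eu and Fu \cite{EF} studied the cyclic sieving phenomenon. Every ridge of $\Delta^s(\Phi)$ lies in $s+1$ facets, so Theorem \ref{thm:FZ} has no analogue for $s\ge2$. The second gives the {\em multi-cluster complexes} $\Delta_k(\Phi)$ of Ceballos, Labb\'e, and Stump \cite{CLS}. The facets of $\Delta_k(A_n)$ are the {\em $k$-triangulations} of an $(n+2k+1)$-gon, i.e., the maximal sets of diagonals no $k+1$ of which cross pairwise. These complexes are vertex-decomposable spheres, and Theorem \ref{thm:FZ} has been expected to extend to them. Polytopality was conjectured by Jonsson in type $A$ (see \cite{J} and \cite[Section 1]{CS}), and Knutson and Miller \cite[Question 6.4]{KM} asked about it for all spherical subword complexes. Much of the work on the problem is directed at the following weaker form.

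\begin{con}\label{con:fan} {\rm (see \cite{BCL,CS,L,M})}
Every multi-cluster complex can be realized as a complete simplicial fan.
\end{con}

Conjecture \ref{con:fan} holds in rank two \cite{CLS}. Bergeron, Ceballos, and Labb\'e \cite{BCL} proved it in type $A_3$ for all $k$. Manneville \cite{M} found fans for $2$-triangulations of polygons with at most 13 vertices, and Crespo Ruiz and Santos \cite{CS} did so for all $k$ in that range, with two exceptions. Polytopes for the double root free subword complexes are given in \cite{BGS,Li}. On the negative side, it is shown in \cite{CS} that one natural construction, by cofactor rigidity, fails for $k\ge3$ and $n\ge5$. We prove that every construction fails when $n$ and $k$ are large.

Let $\Delta$ be a simplicial sphere whose facets have $m$ vertices. An assignment of vectors of $\RR^m$ to the vertices satisfies the {\em wall condition} if every facet gives a basis, and any two facets with a common ridge lie on opposite sides of the hyperplane spanned by that ridge. The rays of a complete fan realizing $\Delta$ satisfy this condition. Our main result is the following.

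\begin{thm}\label{thm:main}
There is an integer $k_0$ such that, for all $k\ge k_0$, all $n>10^9$, and $\Phi$ of type $A_n$, $B_n$, or $D_n$, no assignment of vectors to the vertices of $\Delta_k(\Phi)$ satisfies the wall condition. In particular, $\Delta_k(\Phi)$ is not realizable as a complete simplicial fan.
\end{thm}

\begin{cor}
For $k\ge k_0$ and $m>2k+10^9+1$, the complex of $k$-triangulations of an $m$-gon is not the boundary of any star-shaped simplicial polyhedron, convex or not.
\end{cor}

The proof starts from the reformulation of the wall condition by Gale duality in \cite{BCL}, which prescribes the sign of a determinant for each reduced word of the longest element. Ramsey's theorem then allows us to assume that the vectors form an indiscernible sequence. This device goes back to Ehrenfeucht and Mostowski \cite{EM}, and the rapid growth of such sequences has been used in discrete geometry in \cite{BM,BLN,Por}. We use that growth to factor the determinants repeatedly. For a suitable family of reduced words, the factorization would convert the $3\times3$ permanent into a determinant by changing signs of entries, which is impossible by the classical observation of P\'olya \cite{Po}.

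The plan of the paper is the following. Section 2 contains the definitions and the reduction to indiscernible sequences. The factorization is developed in Section 3, and the family of reduced words is built in Section 4. Theorem \ref{thm:main} is proved in Section 5, and Section 8 of \cite{EF} has its counterpart in Section 6, where we discuss what remains open.

\section{Backgrounds}

\subsection{Multi-cluster complexes}
Let $(W,S)$ be the Coxeter system of $\Phi$, with longest element $w_\circ$. Let $Q$ be a word in $S$ containing a reduced word for $w_\circ$. The {\em subword complex} of $Q$ has as facets the sets of positions whose complements are reduced words for $w_\circ$. It is a vertex-decomposable sphere \cite[Theorem 2.5 and Corollary 3.8]{KM}. Two reduced subwords are related by a {\em flip} if one is obtained from the other by deleting one letter and inserting one letter. Flips correspond to adjacent facets, so they connect all reduced subwords of $Q$ for $w_\circ$.

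Let $c$ be a word using each element of $S$ once. By definition \cite{CLS}, $\Delta_k(\Phi)$ is the subword complex of $c^kw_\circ(c)$, where $w_\circ(c)$ is the lexicographically first subword of $ccc\cdots$ that is a reduced word for $w_\circ$.

\subsection{Gale duality}
The next lemma is the sign condition of \cite{BCL}, restricted to a parabolic subgroup.

\begin{lem}\label{lem:gale}
Suppose that $\Delta_k(\Phi)$ admits vectors satisfying the wall condition. Let $J\subseteq S$, and let $N$ be the length of the longest element $w_J$ of $W_J$. Then the letters of $c^k$ belonging to $J$ can be assigned vectors of $\RR^N$, any $N$ of them independent, with the following property. If two reduced subwords for $w_J$ differ by a flip, then replacing the column of the deleted letter by that of the inserted letter preserves the sign of the determinant.
\end{lem}

\begin{proof}
Let $r_i$ be the given vectors, with $r_i=0$ if position $i$ is not a vertex, and let $v_i$ be their Gale dual. The complement of a facet gives a basis among the $v_i$, and the linear relations among the $v_i$ are $\sum\ell(r_i)v_i=0$ for linear forms $\ell$. Let $G\cup\{i\}$ and $G\cup\{j\}$ be adjacent facets, and let $\ell\ne0$ vanish on $G$. Since $\ell(r_i)\ell(r_j)<0$, the vector $v_i$ is a positive multiple of $v_j$ modulo the vectors outside $G\cup\{i,j\}$. This is the asserted property for $J=S$.

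For general $J$, choose a reduced subword of $w_\circ(c)$ for $w_Jw_\circ$ and pass to the quotient by its vectors. Finally, the property is open, so a small perturbation puts the vectors in general position.
\end{proof}

\subsection{Homogeneous configurations}
Color the points of $\QQ$ by the letters of a finite alphabet so that each color is dense. Every finite set of points, read from left to right, spells a word. The {\em content} of a word is its multiset of letters. A {\em homogeneous configuration} of dimension $d$ is a map $v:\QQ\to R^d$, where $R$ is an ordered field, such that any $d$ distinct points give a basis and the following holds.
\begin{itemize}
\item[(H)] For $p_1<\dots<p_m$, the sign of any fixed integer polynomial in the coordinates of $v(p_1),\dots,v(p_m)$ depends only on the word spelled by these points.
\end{itemize}
Clearly (H) extends to inequalities involving quotients, maxima, and absolute values. Its {\em sign function} $f$ sends a word of length $d$ to the sign of the corresponding determinant.

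A word is {\em labeled} if its letters carry distinct labels from a totally ordered set. For such a word $w$, let $\hat f(w)$ be the sign of the determinant with columns arranged in the order of the labels. When the alphabet generates a finite Coxeter group and $d$ is the length of its longest element, we say that $f$ obeys the {\em flip rule} if $\hat f$ is unchanged by every flip between reduced words for that element, the inserted letter receiving the label of the deleted one. We shall prove the following.

\begin{thm}\label{thm:sign}
In type $A_n$ with $n=10^9$, no sign function obeys the flip rule.
\end{thm}

\begin{pro}\label{pro:ramsey}
Theorem \ref{thm:sign} implies Theorem \ref{thm:main}.
\end{pro}

\begin{proof}
Each group in Theorem \ref{thm:main} has a parabolic subgroup $W_J$ of type $A_{10^9}$. If the theorem fails, then Lemma \ref{lem:gale} provides vectors for arbitrarily large $k$. Regard the vectors of each copy of $c$ as one tuple indexed by $J$, and enumerate both $\QQ$ and the integer polynomials in finitely many tuples. For every $m$, Ramsey's theorem gives $m$ copies of $c$ such that each of the first $m$ polynomials has constant sign on increasing sequences of these copies. Match the first $m$ rationals with these copies in increasing order, and give each rational the vector of its color. Passing to an ultrapower $R$ of $\RR$, we obtain a homogeneous configuration obeying the flip rule.
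\end{proof}

\section{The degeneration of a homogeneous configuration}

A {\em marked word} $u|z$ is a word $uz$ together with a cut. A letter $s$ is written $s^-$ when it is left of the cut and $s^+$ when it is right of the cut. The {\em marked content} is the multiset of these marked letters.

\begin{pro}\label{pro:deg}
Let $f$ be a sign function of dimension $d$. Let $w$ be a word of length $d$ using every letter of the alphabet, and some letter at least twice. After possibly reversing the order of $\QQ$, there are an oriented $d$-dimensional space $V$ over an ordered field and nonzero vectors $\bar v(p)\in V$, for $p\in(-\infty,0)\cup(0,1)$, with the following properties. Regard a finite set of these points as a marked word cut at $0$, and let $V_s^-$ and $V_s^+$ be the spans of the vectors of color $s$ on the two sides.
\begin{enumerate}
\item[(i)] A marked word is independent if and only if independent vectors can be chosen from the subspaces of its letters, one for each letter.
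\item[(ii)] If $u|z$ is a basis, then its determinant has sign $f(uz)$.
\item[(iii)] $V_s^-\subseteq V_s^+$ for every $s$.
\item[(iv)] The marked word $|w$ is a basis. For some $w'$ obtained from $w$ by changing at most one letter, $w'|$ is not a basis.
\end{enumerate}
\end{pro}

For example, take one color and $v(p)=(1,x_p,\dots,x_p^{d-1})$, where each $x_p>0$ is smaller than all powers of the later ones. Then $V^+$ is the whole space and $V^-$ is the first coordinate axis.

\begin{proof}
Call a $d$-set $B$ of points {\em admissible} if its content is obtained from that of $w$ by changing at most one letter. Write $[B]$ for the absolute value of its determinant. By a {\em ratio} we mean
\begin{equation}\label{eqn:ratio}
\gamma=\frac{[Dp]\,[D'q]}{[Dq]\,[D'p]},
\end{equation}
where $p\ne q$ have the same color, the $(d-1)$-sets $D,D'$ avoid the closed interval between them, and all four sets are admissible. Ratios are unaffected by linear maps and by rescaling the vectors, and the inverse of a ratio is a ratio.

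{\em Step 1: a valuation.} There are finitely many patterns of orders and colors in (\ref{eqn:ratio}). Fix a finite set of points containing all patterns, and call a ratio {\em extremal} if it has the pattern of a chosen largest ratio in this set. By (H) and the density of the colors, every ratio supported in an open interval is at most some extremal ratio supported there.

Extremal ratios are at least $2$. Indeed, let $C$ have the content of $w$ with two equal letters removed, and let $p_1<\dots<p_4$ have that color and lie to the right of $C$. Writing $[ij]$ for $[Cp_ip_j]$, we have $[13][24]=[12][34]+[14][23]$. Dividing the left side by either term on the right gives a ratio.

Let $\OO_+$ be the set of $x\in R$ such that $|x|$ is at most a power of some extremal ratio supported in $(0,\infty)$. Define $\OO_-$ in the same way from $(-\infty,0)$. These are convex subrings of $R$, so one contains the other. We claim that they differ. Otherwise, by (H), there is an $m$ such that $\gamma\le(\gamma')^m$ for all extremal ratios $\gamma,\gamma'$ supported in disjoint intervals. Subdividing the interval between $p$ and $q$ in (\ref{eqn:ratio}), we write an extremal ratio as a product $\gamma=\gamma_1\cdots\gamma_M$ of extremal ratios, with $M>m^2$. For $\gamma'$ supported to the right of all of them, this gives
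\[(\gamma')^M\le(\gamma_1\cdots\gamma_M)^m=\gamma^m\le(\gamma')^{m^2},\]
which is false since $\gamma'\ge2$.

Reversing the order if necessary, assume that $\OO:=\OO_+\subsetneq\OO_-$. The convex subring $\OO$ is a valuation ring with ordered residue field $K$. Let $\nu$ be its valuation. All ratios supported in $(0,\infty)$ are units, and some ratio supported in $(-\infty,0)$ is not.

{\em Step 2: coordinates.} For each letter $s$, fix $D_s\subset(2,\infty)$ with the content of $w$ minus $s$. For $p<2$ of color $s$, divide $v(p)$ by $[D_sp]$. Now let $B\subset(0,2)$ be admissible. Moving one point of $B$ without passing another multiplies $[B]$ by a unit. Hence $\nu[B]$ depends only on the word spelled by $B$.

In fact it depends only on the content. Let $\alpha$ and $\beta$ be its values on words $ustz$ and $utsz$. Let $C$ spell $uz$, and choose $p_1<q_1<p_2<q_2<p_3<q_3$ between $u$ and $z$, with $p_i$ of color $s$ and $q_j$ of color $t$. The matrix $(\det(C,p_i,q_j))$ has rank at most $2$. Its entries have valuation $\alpha$ for $i\le j$ and $\beta$ for $i>j$. If $\alpha<\beta$, then the diagonal term of its determinant has smaller valuation than all other terms, which is impossible. By symmetry, $\alpha=\beta$.

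Fix a basis $B_0\subset(1,2)$ with the content of $w$. For a point $p\in(0,2)\setminus B_0$ of color $t$, the coordinate of $v(p)$ along a member of $B_0$ of color $s$ therefore has a valuation $\mu(s,t)$ depending only on $s$ and $t$. We have $\mu(s,s)=0$ and
\begin{equation}\label{eqn:triangle}
\mu(r,s)+\mu(s,t)\ge\mu(r,t).
\end{equation}
To see (\ref{eqn:triangle}) for $r\ne s$, take a $2\times2$ minor of coordinates with rows of colors $r,s$ and columns of colors $s,t$. The minor and one of its two terms have valuation $\mu(r,t)$, and the other term has valuation $\mu(r,s)+\mu(s,t)$.

Fix $r$, and multiply the vectors of each color $t$ by a positive scalar of valuation $-\mu(r,t)$. By (\ref{eqn:triangle}), the vectors at points of $(0,1)$ now have coordinates in $\OO$ with respect to the rescaled $B_0$. Those spelling $w$ have a unit determinant. All the scalars can be computed from a fixed finite set $P\subset(1,\infty)$ containing $B_0$ and the $D_s$. Finally, for every $p<1$, divide the coordinate vector by its largest absolute entry. For $p>0$ this entry is a unit. Let $\bar v(p)\in V=K^d$ be the reduction of the resulting vector. With the appropriate orientation, (ii) holds, and $|w$ is a basis. If all admissible sets in $(-\infty,0)$ reduced to bases, then all ratios supported there would be units. This proves (iv).

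{\em Step 3: the subspaces.} A minor $x$ of the normalized vectors reduces to zero exactly when
\begin{equation}\label{eqn:small}
|x|\gamma^m\le1
\end{equation}
for all $m$ and all extremal $\gamma$ supported in $(0,\infty)$. Consider two sets spelling the same marked word. Any support of $\gamma$ can be matched with one that lies relative to the second set and $P$ as it lies relative to the first set and $P$. Thus, by (H), independence depends only on the marked word. In particular, the vectors of color $s$ in any open interval on one side span the whole of $V_s^\pm$. If a marked word is dependent, then it stays dependent as its points vary in small disjoint intervals, so (i) follows by multilinearity.

For (iii), let points $p_1<\dots<p_j$ of $(0,1)$ give a basis of $V_s^+$, and let $p<0$ have color $s$. Given $\gamma$, choose $p'>0$ of color $s$ to the left of $p_1$ and of the support of $\gamma$. The minors of size $j+1$ of $p',p_1,\dots,p_j$ satisfy (\ref{eqn:small}). By (H), so do those of $p,p_1,\dots,p_j$. Hence $\bar v(p)\in V_s^+$.
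\end{proof}

By (i), whether a marked word is a basis depends only on its marked content. A {\em flat} is a sum of some of the spaces $V_s^\pm$. Given a flat $X$, a marked letter is {\em inner} if its subspace lies in $X$, and {\em outer} otherwise. We say that $X$ is {\em tight} for a marked basis if the basis has $\dim X$ inner letters. A sum of tight flats is tight, and its inner letters in the basis are those of the summands.

\begin{lem}\label{lem:circuit}
Let $w$ be a marked basis and $a$ a marked letter. There is a smallest tight flat $X_w(a)$ for which $a$ is inner. Replacing a letter of $w$ by $a$ gives a basis if and only if that letter is inner for $X_w(a)$.
\end{lem}

\begin{proof}
Add to $w$ a vector representing $a$, and let $X_w(a)$ be the span of the unique circuit. By Proposition \ref{pro:deg}(i), the circuit stays dependent when one member is replaced by any vector of its subspace. Hence its span contains all these subspaces and is a flat. The remaining assertions are the usual properties of a fundamental circuit.
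\end{proof}

\begin{lem}\label{lem:split}
Let $0\ne X\ne V$ be a flat that is tight for some marked basis, and decide to discard either the inner or the outer letters. There is a sign function $g$ of smaller dimension such that every labeled marked basis $w$ for which $X$ is tight satisfies
\[\hat f(w)=\eta\,\hat g(w').\]
Here $w'$ is the subword of kept letters, without marks, and $\eta=\pm1$ depends only on the set of labels of $w$ and on the discarded labeled marked subword.
\end{lem}

\begin{proof}
Fix one such basis, with discarded subword $u|z$ and kept subword $u'|z'$. Put $g(y)=f(uyz)$ and $h(y)=f(u'yz')$. Then $g$ is a sign function: take the quotient by vectors spelling $u$ and $z$, and restrict to an open interval between them.

The determinant of a basis for which $X$ is tight is a product of a determinant in $X$ and one in $V/X$. Given $w$, represent $u$ and $u'$ to the left of all its points, and $z$ and $z'$ to the right. By Proposition \ref{pro:deg}(ii), the product of the two factors has, up to a constant sign, the sign of $g$ on the kept subword times $h$ on the discarded subword. Sorting the labels into these two groups contributes a sign of the stated kind.
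\end{proof}

We refer to this operation as {\em splitting} along $X$. Next we describe what prevents it from separating two letters. A {\em witness} for $\{s,t\}$ in a labeled word is a collection of disjoint pairs of consecutive letters, each consisting of an $s$ and a $t$, such that transposing all the pairs changes the sign of $\hat f$. The letters keep their labels when transposed. A witness is necessarily nonempty.

\begin{lem}\label{lem:witness}
Suppose that a marked basis has witnesses for $\{1,2\}$ and $\{2,3\}$, both on the same side $\epsilon\in\{-,+\}$ of the cut. Then every tight flat contains all or none of $V_1^\epsilon,V_2^\epsilon,V_3^\epsilon$. Moreover, replacing one of the letters $1^\epsilon,2^\epsilon,3^\epsilon$ by another of them gives a basis.
\end{lem}

\begin{proof}
If a tight flat separated the two letters of a witness, then transposing its pairs would change neither the inner nor the outer labeled subword. By Lemma \ref{lem:split}, $\hat f$ would not change. The second assertion follows from the first and Lemma \ref{lem:circuit}.
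\end{proof}

\section{A family of reduced words in type $A_n$}

From now on $n=10^9$, and we suppose that $f$ obeys the flip rule in type $A_n$. We view a word as a wiring diagram on $n+1$ wires, read from left to right. It is reduced when no two wires cross twice. Three consecutive simple transpositions near the middle will be denoted by $1,2,3$ and called {\em active}. All other letters are {\em passive}.

\subsection{The construction}
We first draw a diagram in which certain adjacent strands are grouped into {\em cables}, of two or three strands, with no crossings inside a cable. A cable of two strands is called a {\em token}. Two cables pass through each other completely or not at all. The words of our family arise by inserting one crossing in each token, and three crossings forming a reduced word of $\Sym_3$ in each cable of three strands.

Suppose that two adjacent pairs of strands, from different cables, occupy the four positions permuted by the active letters. They pass through each other by the word
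\[b=2132\quad\mbox{or}\quad b=2312.\]
Insert one crossing, either in the pair that starts above or in the pair that starts below:
\begin{equation}\label{eqn:variants}
\mbox{upper type: } 1b,\ b3; \qquad\qquad \mbox{lower type: } 3b,\ b1.
\end{equation}
We use three kinds of pieces.

\smallskip
{\em Networks.} A network has three cables $B_i$ of three strands and nine tokens, in the initial order
\[B_3,\ B_2,\ B_1,\ Z_1,\ Z_2,\ Z_3,\ P_1,\ Z_1',\ Z_2',\ Z_3',\ P_2,\ P_3.\]
First $B_1,B_2,B_3$ pass in turn through all nine tokens. Then $Z_3,Z_2,Z_1$ pass in turn through $P_1,Z_1',Z_2',Z_3'$. Let $\sigma$ and $\tau$ denote the crossings of the upper two and the lower two strands of $B_i$. When $B_i$ passes a token, we can arrange that either of these pairs passes it as in (\ref{eqn:variants}), the third strand passing before or after.

We designate 18 passages as {\em windows}, six for each $i$. Each window will receive exactly one of its two possible crossings. The six windows of {\em row} $i$, and three ways of filling them, are as follows.
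\[
\begin{array}{c|cccccc}
\mbox{choices}&\sigma,Z_i&\tau,P_1&\sigma,Z_i'&\tau,P_2&\sigma,P_3&Z_i,Z_i'\\ \hline
j=1&Z_i&P_1&\sigma&\tau&\sigma&Z_i'\\
j=2&\sigma&\tau&Z_i'&P_2&\sigma&Z_i\\
j=3&Z_i&\tau&\sigma&\tau&P_3&Z_i'
\end{array}
\]
Given $\pi\in\Sym_3$, fill row $i$ by line $j=\pi(i)$. Then every cable of the network receives the required crossings. Thus $\pi$ prescribes a type for each window.

\smallskip
{\em Triangles.} A triangle consists of three tokens of its own, which pass through each other pairwise. The three passages can be filled in two ways so that each token receives one crossing, and the two ways have opposite types at every passage. We fix one of them. In a $\{1,2\}$-triangle, the upper type is written $12312$ and the lower type $21321$. In a $\{2,3\}$-triangle, they are written $23123$ and $32132$, respectively.

\smallskip
{\em Slots.} There are $288$ further tokens. A slot is a stretch of the diagram during which each of these tokens is brought in turn to the level of the letter $2$. Exactly one of them receives its crossing there.

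\smallskip
We place eight networks, on disjoint cables, one after another. Around each of the 144 windows we pause its network and insert further pieces, forming a {\em unit}
\[\mbox{spare site, slot, two triangles, window, two triangles, slot, spare site.}\]
On each side there is one triangle of each kind. At a {\em spare site}, the four strands of the window occupy the active positions, and the crossing of the window may be inserted there instead. It is then a letter $1$ or $3$, and the window itself reads $b$. A {\em variant} of the window is a choice of $b$ together with the type and place of its crossing. There are 288 slots, and we match them bijectively with the 288 tokens.

It remains to bring each site to the required level. The cables have $8\cdot27+576\cdot6+288\cdot2=4248$ strands, which we keep in one block. To shift the block by one position, we let an unused wire from above or below cross it entirely, after crossing the previously used wires in its way. No two wires cross twice in this process. There are $144(1+2+12+576)=85104$ sites, each requiring fewer than $4248$ shifts. Hence $4\cdot10^8$ auxiliary wires on each side suffice.

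All crossings between strands of two given cables go in the same direction, and the same is true for a cable and an auxiliary wire. Therefore the diagram remains reduced after the insertions. Its permutation does not depend on our choices, since each cable is reversed. We append one fixed word to complete all these diagrams to reduced words for $w_\circ$.

Let $\F_0$ be the resulting family. A member is specified by a permutation for each network, a variant of the prescribed type for each window, and a bijection between the slots and their tokens. Label each inserted letter by its window, its slot, or its passage in a triangle. Give all other letters fixed labels, with the letters $1$ and $3$ of $b$ keeping theirs when commuted.

\subsection{The signs}

\begin{pro}\label{pro:signs}
The following hold for the labeled words of $\F_0$.
\begin{enumerate}
\item[(i)] In every word, each $\{s,t\}$-triangle contains a witness for $\{s,t\}$.
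\item[(ii)] Permute the tokens of three slots, fixing all other choices. The product of the six values of $\hat f$ is $-1$.
\item[(iii)] In one network, fix one variant of each type for each window, and let $\pi$ run over $\Sym_3$, fixing all other choices. The product of the six values of $\hat f$ is $-1$.
\end{enumerate}
\end{pro}

\begin{proof}
For the moment, label the inserted letters by their cables, numbering the three letters of a cable $B_i$ from left to right. We claim that $\hat f$ is then independent of all choices, including the fillings of the triangles. Changing $2132$ to $2312$ is a flip, and so is moving the crossing of a token. The choices for $B_i$ are connected by flips in type $A_2$. Each of these either preserves the order of the three letters or permutes them cyclically, as in $\sigma\tau\sigma\to\tau\sigma\tau$. The claim follows from the flip rule. Hence, for our actual labels, $\hat f$ is a constant times the sign of the bijection between the two systems of labels.

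This gives (ii), because $\Sym_3$ has three odd elements. In (iii), the sign of the bijection is $\operatorname{sgn}(\pi)\prod_i\epsilon_i(\pi(i))$ for certain signs $\epsilon_i(j)$. Each $\epsilon_i(j)$ occurs twice in the product, so the result is again $-1$.

For (i), transposing the first two and the last two letters exchanges $12312$ and $21321$. Doing so in all three passages gives the other filling of the triangle. The tokens are permuted cyclically, which is an even permutation. However, the inserted letter is the first $1$ in $12312$ and the second $1$ in $21321$. Thus the transported labels differ from the prescribed ones by three transpositions, and $\hat f$ changes sign. The case $\{2,3\}$ is symmetric.
\end{proof}

\section{The nonexistence of fan realizations}

We shall shorten the words of $\F_0$ by repeated splitting, passing to subfamilies as we go. The aim is to make the two types of every window in some network leave the same remainder, or else to split off two slots. Either outcome will contradict Proposition \ref{pro:signs}.

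\subsection{The stages}
A {\em stage} consists of a subfamily $\F\subseteq\F_0$, a sign function $g$ of dimension $d$, and, for each $w\in\F$, a labeled subword $\rho(w)$ of length $d$, called its {\em residue}. All residues have the same set of labels. They agree outside the windows, spare sites, and slots, and what remains of a window depends only on its variant. To {\em freeze} a choice is to keep only the words in which it has a specified value. We require the following conditions, and we require that all choices not restricted by them can be made freely.

\begin{enumerate}
\item[(S1)] Some consecutive networks are {\em live}: at first all eight, and later three. All choices in the units of the other networks are frozen, except that in the later situation one {\em detached} slot is unfrozen and its letter has been deleted. The {\em midpoint} is the gap between units halfway through the live networks.

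\item[(S2)] The first live network begins with some {\em finished} units, possibly none, followed by the {\em left current} unit. In the same way, the last live network has a {\em right current} unit followed by finished units. The units between the current ones are {\em intact}: their choices are unrestricted and they have lost no active letter.

\item[(S3)] In a finished unit, the slots are frozen. The window has exactly one variant of each type, and the two have the same labeled residue.

\item[(S4)] In the left current unit, the left slot is frozen and the left spare site is unused. The right slot is unfrozen, and no letter inserted there or at the right spare site has been deleted. The window is either {\em fresh}, meaning that it has lost no letter and retains all other variants, or {\em shortened}. The latter means that, up to exchanging $1$ with $3$ and exchanging the types, its variants have residues
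\begin{equation}\label{eqn:short}
\mbox{upper type: } y12,\ y23;\qquad\qquad\mbox{lower type: } y21,\ y'2;
\end{equation}
together with one variant of each type that has residue $y2$ and uses the right spare site. Here $y$ is a word in active letters, and $y'$ is $y$ with one active letter inserted. The variant $y23$ may be absent if $y'$ contains no $3$. The mirror conditions hold for the right current unit.

\item[(S5)] We have $\hat f(w)=\epsilon(w)\hat g(\rho(w))$ on $\F$, where $\epsilon(w)$ is a product of signs, each depending only on the variant of one window or on the token of one slot.

\item[(S6)] In every residue, each triangle of an intact unit contains a witness with respect to $g$. Call a residue a {\em left test word} if its left current window uses the right spare site. In every left test word, the surviving pairs of each of the two triangles following that window also form a witness. The mirror condition holds for {\em right test words}.
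\end{enumerate}

Whenever a unit becomes current, we freeze its outer slot and stop using its outer spare site. With this convention, Proposition \ref{pro:signs}(i) gives an initial stage with $g=f$ and $\rho(w)=w$. The conditions are symmetric under reversal of the words, since reversal merely exchanges the two lists in (\ref{eqn:variants}).

\subsection{Finding a tight flat}
Apply Proposition \ref{pro:deg} to $g$ and one residue, restricting the alphabet to the letters that occur. In the next statement, addition and subtraction refer to contents.

\begin{pro}\label{pro:event}
At every stage, one of the following holds, up to reversal.
\begin{enumerate}
\item[(A)] There is a cut, at an end or next to a passive letter, at which all residues are bases. A flat $0\ne X\ne V$ is tight for all of them, and their active letters are all inner or all outer.
\item[(B)] There are a left test word $w_0$, a letter $e$ of $w_0$ left of the midpoint, a nonempty set $I\subseteq\{1,2,3\}$, and a splitting along a flat $X$ with the following property. Let $uez$ be any left test word using the position $e$, where $u$ has the same content as in $w_0$. Then $ue|z$ is a basis for which $X$ is tight. The letter $e$ is discarded, and an active letter is discarded exactly when it is left of the cut and belongs to $I$. Moreover, for active $s$ and $t$, the marked contents
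\[
\begin{array}{lll}
{\rm (a)}& ue\ |\ z-t+s,&\\
{\rm (b)}& ue+s\ |\ z-t,& \mbox{if } s\notin I,\\
{\rm (c)}& u+s\ |\ ez-t,& \mbox{if } s\in I,
\end{array}
\]
are bases for which $X$ is tight. In {\rm (a)} and {\rm (b)} the same letters are discarded as before. In {\rm (c)} the letter $s$ is discarded in place of $e$.
\end{enumerate}
\end{pro}

\begin{proof}
Orient the words so that $V_s^-\subseteq V_s^+$, and begin with the cut at the left end. One residue is then a basis. Changing the variant of one window within its type changes at most one active letter of the content, so by Lemma \ref{lem:witness} it takes bases to bases. By (\ref{eqn:variants}), (\ref{eqn:short}), and (S3), every live window has variants of both types whose residues have equal content. Hence all residues are connected to a common content by such changes, and all are bases.

We now move the cut to the right. Left of the midpoint we watch the left test words, and right of it the right test words. Regard the watched words as subwords of one fixed word, and advance the cut one position at a time. By (S6), Lemma \ref{lem:witness} always applies to the right side in the first phase and to the left side in the second.

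\smallskip
{\em First phase.} Suppose that all left test words are bases. Say that an active letter $s$ is {\em blocked} for a test word $w$ if $X_w(s^-)$ contains none of $V_1^+,V_2^+,V_3^+$.

If nothing is blocked and the cut is outside the current window, then all residues are bases. Indeed, the content of any residue comes from that of a test word by removing the spare letter and adding a letter in the window. If the cut separates these two places, use Lemma \ref{lem:circuit}. If they are on the same side, then so are the triangles between them, and Lemma \ref{lem:witness} applies.

If $s$ is blocked at the initial cut, then $X_w(s^-)$ has only passive inner letters in $w$, and (A) holds. Next suppose that nothing is blocked, but passing the next letter $e$ would make a test word $w$ dependent. Then $e^+$ is outer for $X=X_w(e^-)$. The letter $e$ is passive, since otherwise it would be blocked. If $X$ contains the three active spaces $V_s^+$, then it contains the three spaces $V_s^-$. If not, then it contains none of the six, since nothing is blocked. Thus (A) holds.

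We may therefore advance until some letter becomes blocked or the midpoint is reached. Suppose that blocking first occurs, for a test word $w_0$, just after passing $e$. Let $I$ be the set of letters blocked for $w_0$, put $X=\sum_{s\in I}X_{w_0}(s^-)$, and discard the inner letters. The inner active letters are exactly the $s^-$ with $s\in I$. The letter $e^-$ is inner, for otherwise $X$ would have been tight at the preceding cut, and blocking would have occurred there.

A test word $uez$ as in (B) differs in marked content from $w_0$ only in its active letters on the right. Hence the two have the same tight flats among those containing no active space $V_s^+$. In particular, $X$ is tight for $ue|z$, and its blocked set is $I$. Now (a) follows from Lemma \ref{lem:witness}, and (b) from Lemma \ref{lem:circuit}. The content (c) is a basis because $s$ was not blocked at the preceding cut. It has $\dim X$ inner letters without counting $e^+$, so $X$ is tight and $e^+$ is outer. Thus (B) holds.

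\smallskip
{\em Second phase.} At the midpoint all residues are now bases. As long as the right test words remain bases, so do all residues, for cuts outside the right current window. This follows from Lemma \ref{lem:witness} as before, together with $V_s^-\subseteq V_s^+$ when the cut separates the spare site from the window. If the cut reaches the right end, then Proposition \ref{pro:deg}(iv) and Lemma \ref{lem:circuit} give a tight flat other than $0$ and $V$. By Lemma \ref{lem:witness}, (A) holds.

Otherwise, stop just before a letter $e$ whose passage would make a test word $w_0$ dependent. Suppose that, for some such test word $w$, the flat $X_w(e^-)$ contains no active space $V_s^-$. Then it contains no active space $V_s^+$ either, $e$ is passive, and (A) holds. So assume that each of these flats contains $V_1^-,V_2^-,V_3^-$.

Let $X$ be the sum of all flats that are tight for $w_0$ and for which $e^+$ is outer. It contains $X_{w_0}(e^-)$. Discard the outer letters, and let $I$ be the set of active $s$ such that $s^+$ is outer. If $I$ is empty, then $e$ is passive and (A) holds. Otherwise we verify the mirror image of (B).

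Let $w$ be a right test word using $e$ and having the same content as $w_0$ after $e$. It has the same outer letters, so $X$ is tight for it, and passing $e$ would also make it dependent. The mirror images of (a) and (b) follow from Lemma \ref{lem:witness} and $V_s^-\subseteq V_s^+$. For (c), let $s\in I$. By the maximality of $X$, the letter $e^+$ is inner for $X_{w_0}(s^+)$. So $s^+$ can replace $e^+$ in the basis of $V/X$. Since $t^-$ is inner for $X_w(e^-)\subseteq X$, the letter $e^-$ can replace $t^-$ in the basis of $X$. Making both replacements gives the required basis, by Proposition \ref{pro:deg}(i).
\end{proof}

\subsection{Passing through a window}
Assume (B), with $e$ not to the right of the right slot of the left current unit. We say that two variants of the current window {\em merge} if they have opposite types and leave the same word after splitting.

A variant can be carried through the splitting whenever it can be cut so as to give one of the contents (a), (b), (c), where $t$ is the spare letter that it does not use. When $e$ is before the window, (a) applies. When $e$ is after the window, the whole variant lies left of the cut. Then (b) or (c) applies, with $s$ the letter by which the variant exceeds the window of a test word.

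\begin{lem}\label{lem:window}
Either two variants merge, or variants can be retained so that the window is fresh or shortened after splitting. In the latter case, if $e$ is after the window, then $I=\{1\}$ or $I=\{3\}$.
\end{lem}

\begin{proof}
If $e$ is before the window, then the window is unchanged. Assume otherwise, and recall that $e\in I$ if $e$ is active.

Suppose first that the window is fresh. Up to exchanging $1$ and $3$, there are four cases.
\begin{enumerate}
\item[(i)] If $1,3\in I$, then $1b$ and $3b$ merge, by (c).
\item[(ii)] If $e$ is after the window and $I$ meets $\{1,2\}$, then $12312$ and $21321$ merge. They have equal content, and they agree once either the $1$'s or the $2$'s are deleted.
\item[(iii)] If $e$ is the last letter of $b$ and $1\notin I$, then $12312|$ and $2132|1$ merge, by (b) and (a).
\item[(iv)] Either $e$ is the first letter of $b$ and $1\notin I$, or $e$ is the letter $1$ of $b$ and $3\notin I$.
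\end{enumerate}
In case (iv), take $b=2132$ in the first situation, and take $b$ as in $w_0$ in the second. Let $y2$ be what remains of $b$. Cut the upper variant $12312$ as $12|312$ if $b=2132$, and as $123|12$ if $b=2312$. This is an instance of (b) in the first situation and of (a) in the second, and it leaves $y12$. By (a), the variants $b3$ and $b1$ leave $y23$ and $y21$. The variant $3b$ leaves a word $y'2$, whose inserted letter is the initial $3$ if (b) applies and is $e$ if (c) applies. Hence the window becomes shortened.

Now suppose that the window is shortened as in (\ref{eqn:short}), and let $s$ be the inserted letter of $y'$. If $e$ belongs to $y$, then (a) applies to $y12$, $y23$, and $y21$. It also applies to $y'2$ if $s$ comes after $e$. If $s$ comes before $e$, then either (b) applies and $s$ stays, or (c) applies and $e$ becomes the inserted letter. So the window remains shortened. In five further cases there is a merge, as listed below.
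\[
\begin{array}{l|l|c|c}
\mbox{position of $e$}&\mbox{condition}&\mbox{upper type}&\mbox{lower type}\\ \hline
\mbox{the final $2$}&1\notin I& y12| & y2|1\\
\mbox{the final $2$}&1\in I,\ s\in I& y1|2 & y'|2\\
\mbox{the final $2$}&1\in I,\ s\notin I& y2|3 & y'2|\\
\mbox{after the window}&I\cap\{1,2\}\ne\emptyset& y12 & y21\\
\mbox{after the window}&I=\{3\},\ s=3& y23 & y'2
\end{array}
\]
In the third line, $I=\{1,2\}$ and $s=3$, so both words leave the same number of $3$'s and nothing else. The variant $y23$ is used only when $s=3$, and then it is present.

The last case is that $e$ is after the window, $I=\{3\}$, and $s\ne3$. Drop the variant $y23$ and apply (b) to the others. The new $y'$ contains no $3$, so the window remains shortened.
\end{proof}

\subsection{The inductive step}

\begin{pro}\label{pro:step}
Every stage gives rise to a stage of smaller dimension, or else to a contradiction with Proposition \ref{pro:signs}.
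\end{pro}

\begin{proof}
We split along the flat of Proposition \ref{pro:event}. Note that a witness survives if all its letters are kept and the cut separates none of its pairs. This follows by applying Lemma \ref{lem:split} to the word and to its transposed version.

In case (A), discard the class of letters, inner or outer, containing no active letter. The discarded subword is the same for all residues, and all conditions persist.

Now assume (B). If $e$ lies after the two triangles following the current window, then (S6) and Lemma \ref{lem:witness} give
\begin{equation}\label{eqn:full}
I=\{1,2,3\}.
\end{equation}

\smallskip
{\em Case 1: $e$ is not to the right of the right slot of the current unit.} If $e$ is after the two triangles, freeze this slot as in $w_0$. Then the left test words agree up to $e$, apart from the choice of $b$ in a fresh window. Hence Lemma \ref{lem:window} applies simultaneously to all choices in the other units, and these lose no active letter to the right of the cut. The discarded subword depends only on the variant of the current window. So does any relabeling needed to restore a common set of labels or to identify merged residues. Thus (S5) persists. The witnesses in the intact units and in the right current unit survive.

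Suppose that we are in the second alternative of Lemma \ref{lem:window}. By (\ref{eqn:full}), the slot was not frozen. It remains to check (S6) for the two triangles following the window. They are untouched unless $e$ is after the window, in which case we may assume $I=\{3\}$. The witness for $\{1,2\}$ survives. If $e$ is the first letter of a pair $32$ in the other witness, move the cut past the $2$; this is allowed by (b) with $s=t=2$. A test word and its transposed version now have the same marked content and the same discarded subword. By Lemma \ref{lem:split}, the pairs that lose no letter form a witness for the new sign function. We have obtained a new stage.

Suppose instead that two variants merge. Keep only these two, freeze the right slot, and declare the unit finished. If its network has another unit, make the next one current, and we have a new stage. Otherwise, all 18 units are finished. The six words of Proposition \ref{pro:signs}(iii) formed from the retained variants then have the same residue. The variant of a window in row $i$ is determined by $\pi(i)$, so it occurs an even number of times among them. By (S5), the product of the six values of $\hat f$ is $+1$, a contradiction.

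\smallskip
{\em Case 2: $e$ is to the right of that slot.} By (\ref{eqn:full}), the letter inserted in the slot is discarded. This letter is a $2$ whichever token is chosen, so the choice does not affect the marked content. Fix a member of $\F$ with residue $w_0$.

Suppose that eight networks are live, and number them from the left. Freeze all choices outside the units of networks $5,6,7$ as in this member, except for the slot in question. The remaining residues are test words to which (B) applies, because $e$ is left of the midpoint. The discarded subword depends only on the token of that slot. Declaring the slot detached and networks $5,6,7$ live, we obtain a new stage.

Suppose that three networks are live, so that there already is a detached slot. Choose a third slot in an intact unit to the right of the midpoint. Permute the tokens of these three slots in the fixed member of $\F$, and split. By (S5) and Lemma \ref{lem:split}, the value of $\hat f$ on these six words is a product of three signs, each depending on the token of one slot. Every token occurs twice in every slot. Hence the product of the six values is $+1$, contrary to Proposition \ref{pro:signs}(ii).
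\end{proof}

The dimension cannot decrease forever, so Proposition \ref{pro:step} proves Theorem \ref{thm:sign}. By Proposition \ref{pro:ramsey}, this completes the proof of Theorem \ref{thm:main}.

\section{Discussion and remarks}

Only the wall condition was used, so the obstruction applies even if the cones are allowed to cover the space several times. In the Gale dual form of \cite{BCL,L}, Theorem \ref{thm:sign} shows that for large $n$ and $k$ there is no matrix with columns indexed by $c^k$ whose maximal minors have the prescribed signs on all reduced words for $w_\circ$.

We have made no effort to reduce the rank $10^9$, almost all of which is spent on the auxiliary wires in Section 4. The proof gives no numerical value for $k_0$, because Proposition \ref{pro:ramsey} uses compactness. In type $A_n$, fans exist for every $k$ when $n\le3$ \cite{BCL}, and for every $n$ when $k=1$. The failure of the rigidity construction for $k\ge3$ and $n\ge5$ \cite{CS} suggests that much smaller counterexamples may exist.

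\medskip
\noindent{\bf Open Problem.} For which pairs $(n,k)$ is $\Delta_k(A_n)$ realizable as a complete simplicial fan? In particular, is there an $n$ for which $\Delta_3(A_n)$ is not?

\begin{thebibliography}{99}

\bibitem{BCL} N. Bergeron, C. Ceballos, J.-P. Labb\'e, Fan realizations of type $A$ subword complexes and multi-associahedra of rank 3, Discrete Comput. Geom. 54 (2015), 195--231.

\bibitem{BGS} L. Bossinger, M. Gorsky, J. Simental, Torus actions on compactified braid varieties and polytopality of subword complexes, arXiv:2609.12414.

\bibitem{BLN} B. Bukh, P.-S. Loh, G. Nivasch, Classifying unavoidable Tverberg partitions, J. Comput. Geom. 8 (2017), 174--205.

\bibitem{BM} B. Bukh, J. Matou\v{s}ek, Erd\H{o}s--Szekeres-type statements: Ramsey function and decidability in dimension 1, Duke Math. J. 163 (2014), 2243--2270.

\bibitem{CLS} C. Ceballos, J.-P. Labb\'e, C. Stump, Subword complexes, cluster complexes, and generalized multi-associahedra, J. Algebraic Combin. 39 (2014), 17--51.

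\bibitem{CFZ} F. Chapoton, S. Fomin, A. Zelevinsky, Polytopal realizations of generalized associahedra, Canad. Math. Bull. 45 (2002), 537--566.

\bibitem{CS} L. Crespo Ruiz, F. Santos, Realizations of multiassociahedra via rigidity, arXiv:2212.14265.

\bibitem{EM} A. Ehrenfeucht, A. Mostowski, Models of axiomatic theories admitting automorphisms, Fund. Math. 43 (1956), 50--68.

\bibitem{EF} S.-P. Eu, T.-S. Fu, The cyclic sieving phenomenon for faces of generalized cluster complexes, Adv. Appl. Math. 40 (2008), 350--376.

\bibitem{FR} S. Fomin, N. Reading, Generalized cluster complexes and Coxeter combinatorics, Int. Math. Res. Not. (2005), no. 44, 2709--2757.

\bibitem{FZ} S. Fomin, A. Zelevinsky, $Y$-systems and generalized associahedra, Ann. of Math. 158 (2003), 977--1018.

\bibitem{J} J. Jonsson, Generalized triangulations and diagonal-free subsets of stack polyominoes, J. Combin. Theory Ser. A 112 (2005), 117--142.

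\bibitem{KM} A. Knutson, E. Miller, Subword complexes in Coxeter groups, Adv. Math. 184 (2004), 161--176.

\bibitem{L} J.-P. Labb\'e, Combinatorial foundations for geometric realizations of subword complexes of Coxeter groups, arXiv:2003.02753.

\bibitem{Li} Z. Li, Polytopal realization of double root free subword complexes, arXiv:2611.18518.

\bibitem{M} T. Manneville, Fan realizations for some 2-associahedra, Exp. Math. 27 (2018), 377--394.

\bibitem{Po} G. P\'olya, Aufgabe 424, Arch. Math. Phys. 20 (1913), 271.

\bibitem{Por} A. P\'or, Universality of vector sequences and universality of Tverberg partitions, arXiv:1805.07197.

\end{thebibliography}

\end{document}
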